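\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\mc}{\mathcal}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\def\qed{\hfill$\square$}

\begin{document}
\title[The resolvent in variable negative curvature]
{Continuation of the resolvent through the bottom of the spectrum in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be the universal cover of a closed manifold of variable negative curvature, or more generally a Riemannian cover of a closed manifold with non-elementary hyperbolic deck group, and let $E_0$ be the bottom of its spectrum. We prove that $(\Delta-E_0+k^2)^{-1}$ extends holomorphically across $k=0$. On the quotients of $X$ by quasi-convex subgroups, it extends with poles of finite rank. The theorem of Mazzeo and Melrose thus holds near the threshold although the curvature has no limit at infinity. It follows that the spectrum of $X$ begins with an interval of purely absolutely continuous spectrum, that the heat kernel has a complete large time expansion, and that the quotients have finitely many eigenvalues below $E_0$. The proof also applies to symmetric random walks on hyperbolic groups.
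\end{abstract}

\section{Introduction and statements of the results}

This paper is concerned with the continuation of the resolvent of the Laplacian on negatively curved manifolds which have no model at infinity. On an asymptotically hyperbolic manifold of dimension $n+1$, Mazzeo and Melrose \cite{MM} continued $(\Delta-\lambda(n-\lambda))^{-1}$ through the continuous spectrum. Guillarmou \cite{Gu} then showed that this continuation is meromorphic on $\cc$, with poles of finite rank, exactly when the metric is even. These results, like the constructions of Guillop\'e--Zworski \cite{GZ} and Vasy \cite{V}, use a smooth compactification and an explicit operator at the boundary. So does the work of Borthwick \cite{Bo}, where the limit of the curvature may depend on the boundary point. On symmetric spaces one uses homogeneity instead \cite{MV}.

None of this is available on the universal cover of a closed manifold of variable negative curvature. The curvature oscillates along geodesic rays, and the boundary is in general only a H\"older manifold. We show that the resolvent can still be continued through the bottom of the spectrum, with the same square root branching as on $\hh^{n+1}$.\\

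Let us fix the setting. Throughout, $X$ is a connected normal Riemannian cover of a closed manifold of dimension at least $2$, and its deck group $\Gamma$ is a non-elementary word hyperbolic group. We make no assumption on the curvature. We write $\Delta\geq0$ for the Laplacian on functions, $E_0$ for the bottom of its spectrum and $p_t(x,y)$ for the heat kernel. The Green function and the resolvent are
\[G_E(x,y):=\int_0^\infty e^{Et}p_t(x,y)\,dt\quad(E\leq E_0),\qquad
R(k):=(\Delta-E_0+k^2)^{-1}\quad(\Re k>0).\]
On any manifold, $r$ denotes the distance to a fixed point. A meromorphic family of operators is \textsl{finite-meromorphic} if its polar parts have finite rank. For $X=\hh^{n+1}$ one has $k=\lambda-\frac n2$, and $e^{-r}$ is comparable to a boundary defining function.

The closest earlier result is the following. It comes after the work of Gou\"ezel--Lalley \cite{GL} and Gou\"ezel \cite{Go} on random walks.

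\begin{theo}[Ledrappier--Lim \cite{LL}]\label{ll}
If $X$ is the universal cover of a closed manifold of negative curvature, then $t^{3/2}e^{E_0t}p_t(x,y)$ has a positive limit as $t\to\infty$.
\end{theo}

This is obtained from the leading term of $\pl_EG_E$ as $E\uparrow E_0$ and a Tauberian theorem. It gives no continuation past $E_0$ and does not determine the spectral type. Our main result is the continuation itself.

\begin{theo}\label{main}
For every $N>0$ there is $\eps>0$ such that $R(k)$ extends holomorphically to $\{|k|<\eps\}$ with values in $\mc L(e^{-Nr}L^2(X),e^{Nr}L^2(X))$. Its kernel is $G_{E_0}(x,y)e^{v(k;x,y)}$, where $v$ is holomorphic in $k$ and
\[|v(k;x,y)|\leq C|k|(1+\dist(x,y)).\]
Moreover $-\pl_kv(0;x,y)$ is comparable to $\dist(x,y)$ at large distance.
\end{theo}

\begin{cor}\label{ac}
There is $\eps>0$ such that the spectrum of $\Delta$ contains $[E_0,E_0+\eps)$ and is purely absolutely continuous there. The spectral density is an odd analytic function of $\sqrt{E-E_0}$. There are smooth functions $c_j$, with $c_0>0$, such that locally uniformly on $X\times X$
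\[p_t(x,y)\sim e^{-E_0t}\,t^{-3/2}\sum_{j\geq0}c_j(x,y)t^{-j},\qquad t\to\infty .\]
\end{cor}

In variable curvature, the role of the convex co-compact hyperbolic manifolds is played by the quotients of $X$ by quasi-convex subgroups of $\Gamma$. For these we obtain the statement of Mazzeo and Melrose near the threshold.

\begin{theo}\label{quotient}
Let $H\subset\Gamma$ be a quasi-convex subgroup and $Y=H\backslash X$. For every $N>0$ there is $\eps>0$ such that $(\Delta_Y-E_0+k^2)^{-1}$ extends from large real $k$ to a finite-meromorphic family on $\{\Re k>0\}\cup\{|k|<\eps\}$, with values in $\mc L(e^{-Nr}L^2(Y),e^{Nr}L^2(Y))$. In particular $\Delta_Y$ has finitely many eigenvalues in $[0,E_0]$, counted with multiplicity, and no singular spectrum in some interval $(E_0,E_0+\eps')$.
\end{theo}

The same argument works for random walks. For free groups, the next result follows from the algebraicity of the Green function (Aomoto \cite{Ao}, Lalley \cite{La}). For general hyperbolic groups, \cite{Go} gives the leading term of the singularity.

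\begin{theo}\label{walk}
Let $\mu$ be a symmetric probability measure on $\Gamma$ whose support is finite and generates $\Gamma$. Let $z_0$ be the radius of convergence of $\mc G(z,\gamma):=\sum_q\mu^{*q}(\gamma)z^q$. Then all the functions $\mc G(\cdot,\gamma)$ are holomorphic in $\sqrt{z_0-z}$ on a common neighbourhood of $0$. The spectrum of convolution by $\mu$ on $\ell^2(\Gamma)$ contains an interval $(z_0^{-1}-\eps,z_0^{-1}]$ and is purely absolutely continuous there.
\end{theo}

\textsl{Remark}: as far as we know, no interval of absolutely continuous spectrum was known on the universal cover of a general closed negatively curved manifold. Our results are local near $E_0$ and say nothing about higher energies. In the generality of Theorem \ref{main}, a continuation to the whole $k$-plane is in fact impossible (Section 5).\\

The idea is to read the identity $\pl_EG_E=G_E*G_E$ as an autonomous differential equation $\pl_Eu=F(u)$ for $u=\log G_E$, in a Banach space of kernels which are almost additive along geodesics. We prove that $F$ is meromorphic near $\log G_{E_0}$, with a simple pole along a hypersurface. Clearing the denominator gives a holomorphic vector field transverse to this hypersurface. Its integral curve passes through $\log G_{E_0}$, and $E$ has a non-degenerate maximum there. This is the square root.

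Several ingredients have a known origin. The scalar relation between $\pl_EG_E$ and $\pl_E^2G_E$, and the use of a transfer operator with potential $2\log G_E$, are due to \cite{GL,Go}. Analytic dependence of Martin kernels inside the resolvent set appears in \cite{Go2}. Our norm is the one behind the strong hyperbolicity of \cite{NS}. The inequalities of Section 2 go back to Ancona \cite{A} and Anderson--Schoen \cite{AS}, and their uniformity up to $E_0$ to \cite{GL,Go,LL}. We prove them by a different argument, based on a Hardy inequality, which needs no curvature assumption.

Section 2 contains these estimates. The vector field is constructed in Section 3 and integrated in Section 4, where the results are proved. Section 5 gives examples.

\section{Geometry of $X$, Green function up to $E_0$}

\subsection{Gromov products}
Fix a bounded Borel fundamental domain $\mc F$ and $o\in\mc F$. Let $|\cdot|$ be the word length for the generating set $\{s\neq e;\ \dist(\mc F,s\mc F)\leq3\}$, and put
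\[d(x,y):=|\gamma^{-1}\gamma'|\quad\textrm{for }x\in\gamma\mc F,\ y\in\gamma'\mc F.\]
This invariant pseudo-metric is quasi-isometric to $\dist$. From now on $r:=d(o,\cdot)$, which only changes the values of $N$ in the statements. We write $x\sim x'$ if $d(x,x')\leq1$. A \textsl{geodesic} is a sequence $(p_j)$ with $d(p_i,p_j)=|i-j|$. The product $(x|y)_p:=\frac12(d(p,x)+d(p,y)-d(x,y))$ satisfies, for some $\delta\geq1$,
\[(x|z)_p\geq\min\big((x|y)_p,(y|z)_p\big)-\delta .\]

We shall use the following elementary facts. If $(y_i)$ is a geodesic from $y$ to $z$, the triangle inequality shows that $(x|y_i)_y$ is non-decreasing in $i$ and that
\begin{equation}\label{diverge}
d(x,y_i)\geq(y|z)_x+|i-i_0|,\qquad i_0:=(x|z)_y .
\end{equation}
If $(p_j)$ is a geodesic from $x$ to $y$ and $b(z):=(y|z)_x$, then
\begin{equation}\label{branch}
(y|z)_{p_j}-(x|z)_{p_j}=b(z)-j,\qquad \min\big((y|z)_{p_j},(x|z)_{p_j}\big)\leq\delta .
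\end{equation}
Thus $b(z)$ is the position at which $z$ branches off the geodesic.

\begin{lem}\label{cutoff}
(i) There are a finite set $\mc A\subset\Gamma$ and $C>0$ such that for all $\xi,\eta\in\Gamma\cup\pl\Gamma$, some $a\in\mc A$ satisfies $(\eta|a\xi)_e\leq C$.

(ii) There is $\eps_0>0$, and for every $D\geq0$ there are $D'$ and $C$, with the following property. For each $p\in X$ and each non-empty $A\subset X$ there is a smooth function $\chi=\chi_{p,A,D}:X\to[0,1]$, equal to $1$ where $\sup_{y\in A}(y|z)_p\leq D$ and to $0$ where this supremum is at least $D'$, such that
\[|\chi(z)-\chi(z')|+|\nabla\chi(z)|+|\Delta\chi(z)|\leq Ce^{-\eps_0d(p,z)},\qquad z\sim z'.\]
\end{lem}
\textsl{Proof}: (i) Since $\Gamma$ fixes no point of $\pl\Gamma$, for each $(\xi,\eta)$ there is $a$ such that $(\eta,a\xi)$ is not on the diagonal of $\pl\Gamma$. The product is bounded near such a pair, and we conclude by compactness.

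(ii) For small $\eps_0$, the chain construction of visual metrics \cite[Ch. 7]{GH} gives a symmetric function $\omega(z,z')\asymp e^{-\eps_0(z|z')_p}$ which satisfies the triangle inequality. Put $\chi^0:=\min(1,\max(0,M\inf_{y\in A}\omega(y,\cdot)-1))$, with $M$ large in terms of $D$. It has the required values and differences. Then set $\chi:=\sum_\gamma\chi^0(\gamma o)\beta(\gamma^{-1}\cdot)$, where the translates of $\beta\geq0$ form a smooth partition of unity and $\beta$ is supported within Riemannian distance $1$ of $\mc F$.\qed

\subsection{A Hardy inequality}
In the rest of this section $0\leq E<E_0$, and no constant depends on $E$. Note that $E_0>0$ because $\Gamma$ is not amenable \cite{Br}. A \textsl{solution} on a set is a function annihilated by $\Delta-E$ in its interior. At distance at least $1$ from the boundary, non-negative solutions satisfy Harnack's inequality and $|\nabla f|\leq Cf$.

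\begin{lem}\label{finite}
$G_{E_0}$ is finite off the diagonal, and tends to $0$ as $d(x,y)\to\infty$.
\end{lem}
\textsl{Proof}: take $0\leq f\in C_0^\infty(X)$, not zero, and suppose that $g(E):=\cjg G_Ef,f\cjd\to\infty$ as $E\uparrow E_0$. By Harnack's inequality, a subsequence of $\phi_E:=G_Ef/g(E)$ converges locally to a positive $\phi$ with $\Delta\phi=E_0\phi$. For $\psi=\phi\circ\gamma$, the ground state transform gives
\[\int\psi^2|\nabla(\phi_E/\psi)|^2\leq\cjg(\Delta-E_0)\phi_E,\phi_E\cjd\leq g(E)^{-1}\to0 .\]
So $\phi\circ\gamma=c(\gamma)\phi$ for a positive character $c$. The symmetry $\cjg G_Ef,f\circ\gamma\cjd=\cjg G_Ef,f\circ\gamma^{-1}\cjd$ forces $c=1$. Then $\phi$ descends to the closed manifold, which contradicts $E_0>0$.

Hence $w:=(\Delta-E_0)^{-1/2}f\in L^2$, and $\cjg G_{E_0}f,f\circ\gamma\cjd=\cjg w,w\circ\gamma\cjd\to0$ as $|\gamma|\to\infty$. Harnack's inequality gives the pointwise statements.\qed\\

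Near the diagonal, $G_E$ is the Green function of a small ball plus a solution controlled by Harnack's inequality. Consequently, on each set $\{d(x,y)\leq C,\ x\neq y\}$, the functions $G_E$ with $E\in[0,E_0]$ are uniformly comparable to the usual local singularity, and $G_E/G_{E'}\to1$ uniformly as $E\to E'$.

We use the rapid decay property of hyperbolic groups \cite{J,Ha}: convolution by a function $\varphi$ supported in $\{|\gamma|=j\}$ has norm at most $C(1+j)^C\|\varphi\|_{\ell^2}$ on $\ell^2(\Gamma)$.

\begin{lem}\label{hardy}
For $\eta>0$, the kernel $G_E(x,y)e^{-\eta d(x,y)}$ defines an operator bounded on $L^2(X)$, uniformly in $E\in[0,E_0]$. For all $p\in X$ and $f\in H^1(X)$,
\begin{equation}\label{hardyineq}
\int e^{-2\eta d(p,z)}|f|^2dz\leq C_\eta\cjg(\Delta-E)f,f\cjd .
\end{equation}
\end{lem}
\textsl{Proof}: put $g(\gamma):=G_E(o,\gamma o)$ and $s_j:=\sum_{|\gamma|=j}g(\gamma)^2$ for $j\geq1$. We first bound $s_j$ as in \cite{Go}. By the maximum principle, $G_E(x,z)\geq cG_E(x,y)G_E(y,z)$ when $d(x,y),d(y,z)\geq2$. If $|\gamma|=|\gamma'|=j$ is large, Lemma \ref{cutoff}(i) provides $a\in\mc A$ with $\big||\gamma a\gamma'|-2j\big|\leq C$, and then $g(\gamma a\gamma')\geq cg(\gamma)g(\gamma')$. The map $(\gamma,\gamma')\mapsto\gamma a\gamma'$ has bounded multiplicity, because $\gamma$ is close to the $j$-th point of a geodesic from $e$ to the product. Thus $s_j^2\leq C\sup_is_i$. Since $E<E_0$, the sequence $(s_j)$ is summable, so its supremum is attained and is at most $C$.

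By Harnack's inequality and rapid decay, the part $d\geq2$ of our kernel has norm at most $C\sum_j(1+j)^Ce^{-\eta j}$. The part $d\leq1$ is bounded by Schur's test. The case $E=E_0$ follows by monotone convergence. Finally $d(x,y)\leq d(p,x)+d(p,y)$, so $e^{-\eta d(p,\cdot)}(\Delta-E)^{-1}e^{-\eta d(p,\cdot)}$ is uniformly bounded. This is equivalent to (\ref{hardyineq}).\qed

\subsection{Boundary Harnack inequality}
Let $W(p,y,D):=\{z;\ (y|z)_p<D\}$. This set contains the geodesics from $p$ to its points.

\begin{lem}\label{carleson}
For every $D$ there are $D_1$ and $C$ such that each non-negative $L^2$ solution $f$ on $W(p,y,D_1)$ satisfies
\[\int_{(y|z)_p\leq D}e^{-\eps_0d(p,z)}f^2dz\leq Cf(p)^2 .\]
\end{lem}
\textsl{Proof}: let $\chi=\chi_{p,\{y\},D}$ and $t=d(p,\cdot)$. If $D_1-D'$ is large, Harnack chains along geodesics give $f\leq e^{C(1+t)}f(p)$ on $\supp\chi$. Apply (\ref{hardyineq}) to $\chi^lf$, where $l\geq2$:
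\[\int e^{-\eps_0t}\chi^{2l}f^2\leq C\int|\nabla\chi^l|^2f^2\leq C_1l^2\int_{\supp\chi}e^{-2\eps_0t}\chi^{2l-2}f^2 .\]
The region $\{\chi^2\geq2C_1l^2e^{-\eps_0t}\}$ contributes at most half of the left side, which is finite. Outside this region, $\chi^{2l-2}\leq C_le^{-(l-1)\eps_0t}$. It remains to choose $l$ so that this decay beats the growth of $f^2$ and of the volume.\qed

\begin{lem}\label{bhp}
There are $J>\delta$ and $C$ such that if $(x|y)_p\leq\delta$, $d(x,p)\geq J$ and $f$ is a non-negative $L^2$ solution on $W(p,y,J)$, then
\[C^{-1}f(p)G_E(x,p)\leq f(x)\leq Cf(p)G_E(x,p).\]
\end{lem}
\textsl{Proof}: we start with the upper bound, for some large $J_0$ in place of $J$. Let $\chi=\chi_{p,\{y\},2\delta+1}$. Then $\chi(x)=1$ and $\chi f=G_E[\Delta,\chi]f$, so
\[f(x)\leq C\int_{\supp\nabla\chi}e^{-\eps_0d(p,z)}G_E(x,z)f(z)dz .\]
On $\supp\nabla\chi$ we have $2\delta<(y|z)_p\leq C$, hence $(x|z)_p\leq2\delta$ by hyperbolicity. Use the Cauchy--Schwarz inequality, and apply Lemma \ref{carleson} to $f$ on $W(p,y,J_0)$ and to $G_E(x,\cdot)$ on $W(p,x,J_0-1)$. This gives the upper bound.

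For the lower bound, take $J=J_0+l$ with $l>J_0$ large, and let $G^W$ be the Dirichlet Green function of the interior of $W(p,y,J)$. The maximum principle gives $f(x)\geq cf(p)G^W(x,p)$. So it suffices to show that the non-negative $L^2$ solution $h:=G_E(\cdot,p)-G^W(\cdot,p)$ satisfies $h(x)\leq\frac12G_E(x,p)$.

If $d(p,y)<J$, then $W(p,y,J)=X$ and $h=0$. Otherwise, let $q$ be the point at distance $l$ from $p$ on a geodesic from $p$ to $y$. We have $W(q,y,J_0)\subset W(p,y,J)$, and both $(x|y)_q$ and $(x|q)_p$ are at most $(x|y)_p$. Apply the upper bound to $h$ on $W(q,y,J_0)$, and then to $G_E(\cdot,q)$ on $W(p,q,J_0)$:
\[h(x)\leq CG_E(q,p)G_E(x,q)\leq C^2G_E(p,q)^2G_E(x,p).\]
By Lemma \ref{finite}, $C^2G_E(p,q)^2\leq\frac12$ when $l$ is large.\qed\\

For a kernel $u$ and $x\sim x'$, $y\sim y'$, we write
\[\square u:=u(x,y)-u(x',y)-u(x,y')+u(x',y').\]

\begin{prop}\label{ancona}
There is $\bar a>0$ such that $|\square\log G_E|\leq Ce^{-\bar ad(x,y)}$ for all $E\in[0,E_0]$, provided $d(x,y)\geq C$.
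\end{prop}
\textsl{Proof}: we may assume $E<E_0$. Let $(p_j)_{0\leq j\leq m}$ be a geodesic from $x$ to $y$ and $W_j:=W(p_j,y,J)$. By (\ref{branch}), a point $z\in W_{j-2J}$ satisfies $(y|z)_{p_j}\leq\delta$ and $d(z,p_j)\geq J$.

For $j\leq m-C$, the functions $f=G_E(\cdot,y)$ and $f'=G_E(\cdot,y')$ are $L^2$ solutions on $W_j$, and $f'/f$ is bounded above and below there. Let $A_j$ and $B_j$ be the infimum and the supremum of $f'/f$ on $W_j$. One of the non-negative solutions $f'-A_jf$ and $B_jf-f'$ is at least $\frac12(B_j-A_j)f$ at $p_j$. Lemma \ref{bhp}, applied to this solution and to $f$, gives $B_{j-2J}-A_{j-2J}\leq(1-c)(B_j-A_j)$. We iterate, and observe that $x$ and $x'$ belong to every $W_j$.\qed

\section{From the resolvent to a holomorphic vector field}

\subsection{Almost additive kernels}
For $a>0$, let $\mc B_a$ be the Banach space of symmetric, $\Gamma$-invariant Borel functions $u:X\times X\to\cc$ with finite norm
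\[\|u\|_a:=\sup_{x\sim y}|u(x,y)|+\sup_{x\sim x',\,y\sim y'}e^{ad(x,y)}|\square u| .\]
We also use the weaker norm $\|u\|_a^\sharp$, in which $e^{ad}$ is replaced by $e^{ad}/(1+d)$. Fix $\alpha>0$ with $2\alpha<\min(\bar a,\eps_0)$. All the estimates below are uniform for $a\in[\alpha,2\alpha]$.

\begin{lem}\label{additive}
Let $u\in\mc B_a$ and $x\sim x'$. Then
\begin{gather}
|u(x,y)-u(x',y)-u(x,z)+u(x',z)|\leq C\|u\|_ae^{-a(y|z)_x},\label{b1}\\
|u(x,y)-u(x',y)|\leq C\|u\|_a,\qquad|u(x,y)|\leq C\|u\|_a(1+d(x,y)),\label{b2}\\
|u(x,z)-u(x,p)-u(p,z)|\leq C_D\|u\|_a\quad\textrm{if }(x|z)_p\leq D.\label{b3}
\end{gather}
\end{lem}
\textsl{Proof}: for (\ref{b1}), sum $\square u$ along a geodesic from $y$ to $z$ and use (\ref{diverge}). Taking $z=x$ gives (\ref{b2}). For (\ref{b3}), sum (\ref{b1}) with $y=p$ along a geodesic $(x_i)$ from $x$ to $p$, on which $(z|p)_{x_i}\geq d(x_i,p)-D$.\qed\\

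To remove the singularity on the diagonal, set $\kappa:=G_{E_0}$ where $d\leq1$ and $\kappa:=1$ elsewhere. Put $u_E:=\log(G_E/\kappa)$ off the diagonal, $u_E:=0$ on it, and $u_*:=u_{E_0}$. By Proposition \ref{ancona}, the family $(u_E)_{0\leq E\leq E_0}$ is bounded in $\mc B_{\bar a}$. It is continuous in $E$, uniformly on each set $\{d\leq C\}$, so it is continuous in $\mc B_{2\alpha}$. For $E<E_0$, the identity $\pl_EG_E=G_E*G_E$ reads pointwise
\begin{equation}\label{ode}
\pl_Eu_E=F(u_E),\qquad
F(u)(x,y):=\int_X\frac{\kappa(x,z)\kappa(z,y)}{\kappa(x,y)}\,e^{u(x,z)+u(z,y)-u(x,y)}dz,
\end{equation}
with $1/\kappa=0$ on the diagonal. Our goal is to continue $F$ meromorphically near $u_*$.

\subsection{A transfer operator}
Let $\mc H$ be the Banach algebra of Borel functions on $X$ with finite norm
\[\|\varphi\|:=\|\varphi\|_\infty+\|\mc D\varphi\|_\infty,\qquad
\mc D\varphi(z):=e^{\alpha r(z)}\sup_{z'\sim z}|\varphi(z)-\varphi(z')| .\]
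By (\ref{diverge}), $|\varphi(z)-\varphi(z')|\leq C\|\varphi\|e^{-\alpha(z|z')_o}$ for all $z,z'$. So $\varphi$ has H\"older boundary values on $\pl\Gamma$, and we denote their supremum norm by $|\varphi|_\pl$. The unit ball of $\mc H$ is totally bounded for this seminorm. By Lemma \ref{cutoff}(i), for each $z$ there is $\xi\in\pl\Gamma$ with $(z|\xi)_o\geq r(z)-C$. Hence
\begin{equation}\label{tail}
|\varphi(z)|\leq|\varphi|_\pl+Ce^{-\alpha r(z)}\|\varphi\| .
\end{equation}

We want to continue in $u\in\mc B_\alpha$ the functional
\[\ell_u(\varphi):=\int_Xe^{2u(o,z)}\varphi(z)dz .\]
Choose $D$ large, then an integer $L\geq2D'+1$ large, and let $\Sigma:=\{s\in\Gamma;\ L\leq|s|\leq3L\}$. For $s\in\Sigma$ put
\[\chi_s:=\chi_{so,\{o\},D},\qquad
\psi_s:=\frac{\chi_s}{\max(1,\sum_{s'}\chi_{s'})},\qquad\psi_0:=1-\sum_{s\in\Sigma}\psi_s .\]
These functions are non-negative and belong to $\mc H$. If $r(z)\geq L$, some $so$ lies on a geodesic from $o$ to $z$, so $\psi_0(z)=0$. If $\psi_s(sz)\neq0$, then $(o|sz)_{so}<D'$, so $r(sz)\geq r(z)+1$. Define
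\[T_u\varphi(z):=\sum_{s\in\Sigma}w_s(z)\varphi(sz),\qquad w_s(z):=e^{2u(s^{-1}o,z)-2u(o,z)}\psi_s(sz).\]
By Lemma \ref{additive}, $u\mapsto T_u$ is holomorphic from $\mc B_\alpha$ to $\mc L(\mc H)$. The function $T_u^q\varphi$ depends only on the restriction of $\varphi$ to $\{r\geq q\}$. A change of variables gives, for $\varphi$ with bounded support,
\begin{equation}\label{renewal}
\ell_u(\varphi)=\ell^0_u(\varphi)+\ell_u(T_u\varphi)=\sum_{q\geq0}\ell_u^0(T_u^q\varphi),\qquad \ell_u^0(\varphi):=\ell_u(\psi_0\varphi).
\end{equation}
For real $u$, this extends to all $\varphi\geq0$ by monotone convergence.

\begin{lem}\label{pf}
For real $u\in\mc B_\alpha$, the spectral radius $\rho(u)$ of $T_u$ is a positive simple eigenvalue, and the rest of the spectrum lies in a smaller disc. The spectral projector is $\varphi\mapsto\nu(\varphi)h$, where $h\geq0$ is positive on $\pl\Gamma$, and $\nu(\varphi)>0$ whenever $\varphi\geq0$ and $|\varphi|_\pl\neq0$. Moreover $\ell_u^0(h)>0$, and $\ell_u(1)<\infty$ if and only if $\rho(u)<1$.
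\end{lem}
\textsl{Proof}: write $T=T_u$. We first prove a mixing property:

$(*)$ if $U\subset\pl\Gamma$ is open and non-empty, then for all large $q$ and all $\xi\in\pl\Gamma$ there are $s_1,\dots,s_q\in\Sigma$ with $s_1\cdots s_q\xi\in U$ and $w_{s_i}(s_{i+1}\cdots s_q\xi)>0$ for every $i$.

Let $\gamma$ be the point at distance $2Lq$ on a ray from $e$ to a fixed point of $U$. Choose $a\in\mc A$ with $(\gamma^{-1}|a\xi)_e\leq C$, and set $g_q:=\gamma a$. A ray from $e$ to $g_q\xi$ passes at bounded distance from $\gamma$ and $g_q$, so $g_q\xi\in U$ for large $q$. For $0\leq i<q$, let $g_i$ be the point of this ray at distance $2Li$, and put $s_i:=g_{i-1}^{-1}g_i$. Then $|s_i|=2L+O(1)$ and $(g_{i-1}|g_q\xi)_{g_i}=O(1)$, with bounds independent of $D$ and $L$. This proves $(*)$ when $D$ and $L$ are large.

Let $\rho:=\lim\|T^q1\|_\infty^{1/q}$, which is positive by $(*)$, and let $\rho'>\rho$. By (\ref{tail}),
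\[\|T^q\varphi\|_\infty\leq C\rho'^q(|\varphi|_\pl+e^{-\alpha q}\|\varphi\|).\]
Since $r(sz)\geq r(z)+1$ when $w_s(z)\neq0$, we also have $\mc D(T\varphi)\leq e^{-\alpha}T(\mc D\varphi)+C\|\varphi\|_\infty$ pointwise. Iterating this inequality gives
\[\|T^q\varphi\|\leq C\rho'^q\big(qe^{-\alpha q}\|\varphi\|+|\varphi|_\pl\big),\qquad q\geq1.\]
So the spectral radius is $\rho$. By Nussbaum's formula \cite{Nu}, used as in \cite{He}, the essential spectral radius is at most $e^{-\alpha}\rho$. The same bound holds for the spectral radius on $\{|\varphi|_\pl=0\}$. Generalized eigenfunctions for eigenvalues of modulus $\rho$ are therefore determined by their boundary values.

As $T$ is positive, $\rho$ is a pole of its resolvent, and the leading Laurent coefficient is a positive operator. Applying this coefficient to $1$ gives $h\geq0$, not zero, with $Th=\rho h$. By $(*)$, $h>0$ on $\pl\Gamma$. Conjugation by $h$ turns $\rho^{-1}T$ into a Markov operator on $C(\pl\Gamma)$, so there is no Jordan block of modulus $\rho$.

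Let $f$ be an eigenfunction of this Markov operator with eigenvalue $\zeta$, $|\zeta|=1$, and let $|f|$ be maximal at $\xi$. Then $f=\zeta^qf(\xi)$ at all points $s_1\cdots s_q\xi$ of positive weight. By $(*)$, $\zeta=1$ and $f$ is constant. This proves the spectral statement. The functional $\nu$ is positive and depends only on boundary values, so its strict positivity also follows from $(*)$.

Since $h$ is positive near infinity, $\ell_u(h)>0$. By (\ref{renewal}), $\ell_u(h)=\ell_u^0(h)\sum_q\rho^q$. Hence $\ell_u^0(h)>0$, and $\ell_u(1)<\infty$ implies $\rho<1$. The converse follows from (\ref{renewal}).\qed\\

For $E<E_0$, the function $G_E(o,\cdot)$ is in $L^2$ away from $o$, so $\rho(u_E)<1$. Hence $\rho(u_*)\leq1$. By analytic perturbation theory, the eigenvalue $\rho(u)$ is holomorphic on a ball $\mc U:=\{\|u-u_*\|_\alpha<\eta_0\}$. Put
\[Z(u):=1-\rho(u),\qquad\tilde\ell_u:=Z(u)\,\ell_u^0\circ(1-T_u)^{-1}.\]
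If $\eta_0$ is small, $\tilde\ell_u$ extends to a bounded holomorphic map from $\mc U$ to $\mc H^*$. On the non-empty open set $\mc U_-:=\{u\in\mc U;\ \rho(\Re u)<1\}$, the integral $\ell_u$ converges absolutely and $\tilde\ell_u=Z(u)\ell_u$. If $Z(u_*)=0$, then $\tilde\ell_{u_*}=\ell^0_{u_*}(h)\,\nu$.

\subsection{The vector field}
\begin{prop}\label{field}
For all $x,y$, the function $Z(u)F(u)(x,y)$ extends from $\mc U_-$ to a holomorphic function $V(u)(x,y)$ on $\mc U$. For $a\in[\alpha,2\alpha]$,
\begin{equation}\label{vbound}
\|V(u)\|_a^\sharp\leq C\quad\textrm{if }\|u-u_*\|_a<\eta_0 .
\end{equation}
\end{prop}
\textsl{Proof}: let $m=d(x,y)$. Write $F=F^\flat+F^\natural$, where $F^\natural$ is obtained by replacing $\kappa(x,z)\kappa(z,y)$ by $1$ in (\ref{ode}).

The integrand of $F^\flat$ is supported where $z\sim x$ or $z\sim y$, so $F^\flat$ is entire in $u$. It is bounded when $m$ is bounded, because the local convolution of $\kappa$ with itself is at most $C\kappa$. For large $m$, it is the sum of
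\[\int_{z\sim x}(\kappa(x,z)-1)\,e^{u(x,z)}e^{u(z,y)-u(x,y)}dz\]
and of the symmetric term. Replacing $y$ by $y'\sim y$ changes this integral by $O(e^{-am})$. Hence $\|F^\flat(u)\|_a\leq C$.

For $F^\natural$, take a geodesic $p_j=\gamma_jo$, $0\leq j\leq m$, with $d(p_0,x)=d(p_m,y)=0$, and let $b(z)=(y|z)_x$. Put $\chi_j:=\chi_{p_j,\{y\},\delta}$ for $0\leq j<m$, $\chi_{-1}:=0$, $\chi_m:=1$, and $\theta_j:=\chi_j-\chi_{j-1}$. Then $\sum_j\theta_j=1$ and $\|\theta_j\circ\gamma_j\|\leq C$. By (\ref{branch}), $\theta_j$ vanishes unless $|b-j|\leq C_0$, for some constant $C_0$. With
\[\Psi_j^{x,y}(z):=u(x,z)+u(y,z)-u(x,y)-2u(p_j,z),\]
we have on $\mc U_-$
\begin{equation}\label{vformula}
Z(u)F^\natural(u)(x,y)=\frac1{\kappa(x,y)}\sum_{j=0}^m\tilde\ell_u\big((\theta_je^{\Psi_j^{x,y}})\circ\gamma_j\big).
\end{equation}

On $X_j:=\{|b-j|\leq C_0+1\}$, both $(x|z)_{p_j}$ and $(y|z)_{p_j}$ are bounded. Consider the algebra norm
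\[\|\varphi\|_{X_j}:=\sup_{X_j}|\varphi|+\sup_{z\sim z'\in X_j}e^{\alpha d(p_j,z)}|\varphi(z)-\varphi(z')|,\]
for which $\|(\theta_j\varphi)\circ\gamma_j\|\leq C\|\varphi\|_{X_j}$. By (\ref{b3}), $\Psi_j^{x,y}$ is bounded on $X_j$. By (\ref{b1}), its differences in $z$ are
\[O(e^{-a(x|p_j)_z}+e^{-a(y|p_j)_z})=O(e^{-ad(p_j,z)}).\]
So $\|\Psi_j^{x,y}\|_{X_j}\leq C\|u\|_a$. The right side of (\ref{vformula}) is therefore holomorphic on $\mc U$ and is $O(1+m)$. This defines $V$. By uniqueness of analytic continuation, $V(u)$ is independent of the choices, symmetric, $\Gamma$-invariant and Borel.

It remains to estimate $\square V$ for large $m$, where $\kappa=1$. Again by uniqueness, we may use the same $p_j$ and $\theta_j$ for the four pairs occurring in $\square V$. Put
\[A:=\Psi_j^{x',y}-\Psi_j^{x,y}=u(x',z)-u(x,z)-u(x',y)+u(x,y),\qquad A':=\Psi_j^{x,y'}-\Psi_j^{x,y}.\]
By (\ref{b1}), $A=O(e^{-ab(z)})=O(e^{-aj})$ on $X_j$. Its differences in $z$ are $O(e^{-ad(x,z)})=O(e^{-aj}e^{-ad(p_j,z)})$. Thus
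\[\|A\|_{X_j}\leq Ce^{-aj},\quad\textrm{and similarly}\quad\|A'\|_{X_j}\leq Ce^{-a(m-j)} .\]
Finally $\Psi_j^{x',y'}=\Psi_j^{x,y}+A+A'-\square u$, where $\square u=O(e^{-am})$ does not depend on $z$. Hence
\[\square e^{\Psi_j}=e^{\Psi_j^{x,y}}\Big((e^A-1)(e^{A'}-1)+e^{A+A'}(e^{-\square u}-1)\Big)\]
has norm $O(e^{-am})$ on $X_j$. Summing over the $m+1$ values of $j$ gives (\ref{vbound}).\qed\\

Let $V_*:=V(u_*)$. It belongs to $\mc B_\alpha$, by (\ref{vbound}) with $a=2\alpha$. We now show that $V$ is transverse to $\{Z=0\}$.

\begin{lem}\label{transverse}
If $Z(u_*)=0$, then $V_*(x,y)\geq c\,d(x,y)$ for $d(x,y)\geq2$, and $d\rho(u_*)V_*>0$.
\end{lem}
\textsl{Proof}: using Lemma \ref{cutoff}(ii), choose $\varphi_1,\varphi_2,\varphi_3\in\mc H$ with values in $[0,1]$ and non-zero boundary values, supported in small neighbourhoods of three distinct points of $\pl\Gamma$. Points in two different supports have bounded product at $o$. By hyperbolicity, any point of $X$ therefore has bounded product with all points of at least two of the supports.

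With the notation of the previous proof, we can thus choose for each $j$ an index $i(j)$ such that $(x|z)_{p_j}$ and $(y|z)_{p_j}$ are bounded on $\gamma_j\supp\varphi_{i(j)}$. These sets have bounded overlap, by (\ref{branch}). Then (\ref{b3}) gives $F(u_E)(x,y)\geq c\sum_j\ell_{u_E}(\varphi_{i(j)})$. Multiply by $Z(u_E)>0$ and let $E\uparrow E_0$:
\[V_*(x,y)\geq c\,(m+1)\,\ell^0_{u_*}(h)\min_i\nu(\varphi_i).\]
This is the first claim.

Fix $z$ with $h(z)>0$. For $t>0$, replacing $u_*$ by $u_*+tV_*$ multiplies the term of $T^q1(z)$ indexed by $g=s_1\cdots s_q$ by $e^{2t(V_*(o,gz)-V_*(o,z))}$. For non-zero terms $r(gz)\geq q$, so this factor is at least $e^{2t(cq-C)}$. Since $T_{u_*}^q1(z)\geq h(z)/\|h\|_\infty$, we obtain $\rho(u_*+tV_*)\geq e^{2ct}$. The second claim follows.\qed

\section{Proofs of the results}

The field $V$ loses a factor $1+d$. We compensate by letting the exponent $a$ decrease with time, as in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}.

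\begin{lem}\label{flow}
There are $\tau>0$ and a holomorphic map $u:\{|\sigma|<\tau\}\to\mc U$ such that, pointwise on $X\times X$,
\begin{equation}\label{integral}
u(\sigma)=u_*-\int_0^\sigma V(u(\sigma'))d\sigma' .
\end{equation}
Any solution of (\ref{integral}) for small $\sigma\geq0$ which is continuous in $\mc B_{2\alpha}$ coincides with $u$ near $0$.
\end{lem}
\textsl{Proof}: by (\ref{vbound}) and Cauchy's inequality,
\[\|V(u)-V(\tilde u)\|_a^\sharp\leq C\|u-\tilde u\|_a\]
on the closed ball of $\mc B_a$ with centre $u_*$ and radius $\eta_0/3$. Put $a(s):=2\alpha-\alpha s/\tau$. For $0\leq s\leq\tau$ and $d\geq0$,
\[\int_0^s(1+d)e^{-a(s')d}ds'\leq\tau(1+\alpha^{-1})e^{-a(s)d}.\]
Consider the complete metric space of pointwise holomorphic families satisfying
\[\sup_{|\sigma|<\tau}\|u(\sigma)-u_*\|_{a(|\sigma|)}\leq\eta_0/3 .\]
Such families are bounded in $\mc B_\alpha$, hence holomorphic with values in $\mc B_\alpha$. For small $\tau$, the two inequalities above show that the right side of (\ref{integral}) is a contraction of this space. The same estimate on a real interval gives uniqueness.\qed\\

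\textsl{Proof of Theorem \ref{main}}: for $E<E_0$ close to $E_0$, set
\[\sigma(E):=\int_E^{E_0}\frac{dE'}{Z(u_{E'})}.\]
This is finite if $Z(u_*)>0$. If $Z(u_*)=0$, fix $x,y$ with $d(x,y)\geq2$. By (\ref{ode}),
\[u_*(x,y)-u_E(x,y)=\int_E^{E_0}\frac{V(u_{E'})(x,y)}{Z(u_{E'})}dE' .\]
The numerator has a positive limit at $E_0$ by Lemma \ref{transverse}, so $\sigma(E)$ is finite in this case too.

As a function of $\sigma$, the curve $u_E$ solves (\ref{integral}), so it coincides with the solution $u(\sigma)$ of Lemma \ref{flow}. The inverse of $\sigma(E)$ is then the restriction of the holomorphic function
\[E(\sigma):=E_0-\int_0^\sigma Z(u(\sigma'))d\sigma' .\]

Suppose that $Z(u_*)>0$. Then $E$ is a local coordinate at $\sigma=0$. By (\ref{b2}), all the functions $\cjg G_Ef,f\cjd$ with $f\in C_0^\infty(X)$ extend holomorphically to a common disc around $E_0$. By Stone's formula, $E_0$ is not in the spectrum, which is absurd.

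So $Z(u_*)=0$. Then $E'(0)=0$, and $E''(0)=-d\rho(u_*)V_*<0$ by Lemma \ref{transverse}. Therefore $k=\sqrt{E_0-E(\sigma)}$ is a holomorphic local coordinate at $\sigma=0$, positive for $\sigma>0$. The function $v(k):=u(\sigma(k))-u_*$ is holomorphic with values in $\mc B_\alpha$, and $\pl_kv(0)=-cV_*$ with $c>0$. The estimates on $v$ follow from (\ref{b2}) and Lemma \ref{transverse}.

Finally, let $G(k):=G_{E_0}e^{v(k)}$. Then
\[e^{-Nr(x)}|G(k;x,y)|e^{-Nr(y)}\leq CG_{E_0}(x,y)e^{(C|k|-N)d(x,y)} .\]
By Lemma \ref{hardy}, $G(k)$ defines a holomorphic family in $\mc L(e^{-Nr}L^2,e^{Nr}L^2)$ for $|k|$ small in terms of $N$. It equals $R(k)$ for small $k>0$, hence for $\Re k>0$.\qed\\

\textsl{Proof of Corollary \ref{ac}}: since $R(k)$ is bounded near $0$ in the weighted spaces, Stone's formula shows that the spectral measures of compactly supported functions are absolutely continuous on a fixed interval $[E_0,E_0+\eps)$. These functions are dense in $L^2(X)$. The kernel of the spectral density at $E=E_0+\lambda^2$ is
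\[\frac{G(-i\lambda)-G(i\lambda)}{2\pi i}=\frac\lambda\pi\,\Theta+O(\lambda^3),\qquad\Theta:=-\pl_kG(0).\]
It is odd and holomorphic in $\lambda$. It is annihilated by $\Delta_x+\Delta_y-2E$, so it is holomorphic with values in $C^\infty(X\times X)$.

The function $\Theta$ is a non-negative solution at energy $E_0$ in each variable, and it is positive at large distance. So it is positive everywhere. The density is thus non-zero for small $\lambda>0$, and the spectrum contains an interval starting at $E_0$.

Now write $p_t$ as the Laplace transform of the spectral measure. The part of the spectrum above $E_0+\eps/2$ contributes $O(e^{-(E_0+\eps/2)t})$, locally uniformly. Watson's lemma applied to the remaining part gives the expansion, with $c_0=\Theta/(2\sqrt\pi)$.\qed\\

\textsl{Proof of Theorem \ref{quotient}}: we build a parametrix in the manner of \cite{MM,GZ}, with Theorem \ref{main} in place of the hyperbolic model. It suffices to treat $N<\eps_0/2$. Let $\pi:X\to Y$ be the projection and $\pi_*f:=\sum_{g\in H}f\circ g$. On $Y$ we use the weight $r_H:=d(\cdot,Ho)$.

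Quasi-convexity means that geodesics between points of $Ho$ stay at bounded distance from $Ho$. It follows that there is $D$ such that $r_H(z)=r(z)$ implies $(z|go)_o\leq D$ for all $g\in H$. Indeed, the point at distance about $(z|go)_o$ on a geodesic from $o$ to $z$ is at bounded distance from $Ho$, so $r_H(z)\leq r(z)-(z|go)_o+C$.

Let $\chi_1:=\chi_{o,Ho,D}$. Every $H$-orbit meets $\{\chi_1=1\}$. Let $\chi_2$ be a cutoff of the same kind, equal to $1$ on $\supp\chi_1$. For $z\in\supp\chi_2$ we have
\[d(z,go)\geq r(z)+|g|-C,\qquad g\in H.\]
So $r_H=r+O(1)$ on $\supp\chi_2$. If $z$ and $gz$ both lie in $\supp\chi_2$, applying this inequality to each of them gives $|g|\leq C$. Thus $\pi$ has bounded multiplicity on $\supp\chi_2$.

Put $\phi:=\chi_1/\pi^*\pi_*\chi_1$ and $Q(k):=\pi_*\chi_2R(k)\phi\,\pi^*$. Since $\pi_*\phi=1$,
\[(\Delta_Y-E_0+k^2)Q(k)=1+K(k),\qquad K(k):=\pi_*[\Delta,\chi_2]R(k)\phi\,\pi^* .\]
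By Theorem \ref{main} and elliptic regularity, $R(k)$ is holomorphic on $\{\Re k>0\}\cup\{|k|<\eps\}$ as a map from $e^{-Nr}L^2$ to $e^{Nr}H^2$. The coefficients of $[\Delta,\chi_2]$ and their first derivatives are $O(e^{-\eps_0r})$, by the construction in Lemma \ref{cutoff}. So $K(k)$ maps $e^{-Nr_H}L^2(Y)$ into $e^{(N-\eps_0)r_H}H^1(Y)$, and it is compact on $e^{-Nr_H}L^2(Y)$. Its norm tends to $0$ as $k\to+\infty$, because $\|R(k)\|_{L^2\to H^1}\to0$.

By the analytic Fredholm theorem, $Q(k)(1+K(k))^{-1}$ is finite-meromorphic. For large $k>0$ it takes values in $H^2(Y)$, so it is the resolvent. It has finitely many poles on $[0,\sqrt{E_0}]$ and none in a punctured disc around $0$. The spectral assertions then follow from the spectral theorem and Stone's formula.\qed\\

\textsl{Proof of Theorem \ref{walk}}: take $X=\Gamma$ with the counting measure, $\Delta f=f-f*\mu$ and $\kappa=1$. Then $E_0=1-z_0^{-1}$, and $G_E(x,y)=z\,\mc G(z,x^{-1}y)$ with $z=(1-E)^{-1}$. Gou\"ezel \cite[\S2]{Go} proves the strong Ancona inequality uniformly for $1\leq z\leq z_0$; in particular $\mc G(z_0,\cdot)$ is finite and the estimate of Proposition \ref{ancona} holds. So $u_E=\log G_E$ is bounded in $\mc B_{\bar a}$ and continuous in $\mc B_{2\alpha}$.

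Apart from this, Section 3 and the construction of $v(k)$ use only the geometry of $\Gamma$, the resolvent identity, the square integrability of $G_E(o,\cdot)$ for $E<E_0$, and the fact that $E_0$ is in the spectrum. They apply unchanged, with $F^\flat=0$. The spectral statement follows from Stone's formula as in Corollary \ref{ac}: the density is not identically zero, since $\Theta$ is positive at large distance.\qed

\section{Examples}

On $\hh^3$ everything is explicit. With $t=\dist(x,y)$, we have $G(k)=e^{-kt}/(4\pi\sinh t)$. So $v=-kt$ and $F(u_E)=t/(2k)$, which displays the simple pole of $F$ and the linear growth of $V_*$. Our formula for $c_0$ gives $(4\pi)^{-3/2}t/\sinh t$, in agreement with the known heat kernel.

For a closed manifold of variable negative curvature, Theorem \ref{quotient} applies to the covers defined by cyclic subgroups, by Schottky subgroups, and by the fundamental groups of closed totally geodesic submanifolds. On a closed surface of genus at least $2$, every finitely generated subgroup is quasi-convex. The theorem then applies to every cover with finitely generated fundamental group, for an arbitrary metric on the surface.

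We finish by showing that Theorem \ref{main} cannot be made global under our assumptions. Lled\'o and Post \cite{LP} construct, for residually finite groups and in particular for free groups, Riemannian covers of closed manifolds whose spectrum has gaps. Take such an $X$ with $\Gamma$ free of rank $2$, and $0\leq f\in C_0^\infty(X)$ not zero. Suppose that $\cjg R(k)f,f\cjd$ continued meromorphically to a neighbourhood of the imaginary axis. The spectral density of $f$ would then be a meromorphic function of $\sqrt{E-E_0}$ which vanishes on a gap, and so vanishes identically. This contradicts $\Theta>0$.

\end{document}
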